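# Instability of steady convection rolls at large Rayleigh number and infinite Prandtl number

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study steady two-dimensional rolls in Rayleigh–Bénard convection between no-slip plates at infinite Prandtl number. Computations by Busse in 1967 indicate that rolls of every wavelength lose stability when the Rayleigh number $\mathrm{Ra}$ is large, so that the region of stable rolls (the *Busse balloon*) is bounded. We prove this for all mirror-symmetric rolls with period $\Gamma\le \mathrm{Ra}^{1/2}$, a range containing every wavelength at which conduction is unstable. By a roll we mean a periodic steady state with a bounded number of updrafts per period; this number may even grow like a small power of $\mathrm{Ra}$. The proof has two parts. First, we establish the upper bound $\mathrm{Nu}\lesssim (\mathrm{Ra}/\Gamma^2)^{1/5}\log^2\mathrm{Ra}$ for the Nusselt number of a roll, with the exponent predicted by Roberts. Second, we show that any symmetric steady state transporting this little heat has a growing cross-roll mode. No asymptotic description of the rolls is assumed.

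## 1. Introduction

We consider a fluid between two rigid horizontal plates, heated from below, in the limit of infinite Prandtl number. This is a standard model for convection in very viscous liquids. The temperature $T$ and the velocity $u$ solve

$$
\begin{cases}
\partial_tT+u\cdot\nabla T=\Delta T,\qquad -\Delta u+\nabla p=\mathrm{Ra}\,Te_z,\qquad \nabla\cdot u=0,\\
u|_{z=0,1}=0,\qquad T|_{z=0}=1,\qquad T|_{z=1}=0,
\end{cases}\tag{1.1}
$$

for $(x,y,z)\in\mathbb R^2\times(0,1)$. When the Rayleigh number exceeds $\mathrm{Ra}_c\approx1708$, the conduction state $T=1-z$ gives way to steady rolls. The set of wavenumbers and Rayleigh numbers at which these rolls are stable is called the *Busse balloon*. Busse [2] computed it for (1.1) and found that it closes at $\mathrm{Ra}\approx 22600$, through an instability to a second family of rolls at right angles to the first. This *cross-roll* instability was then observed in experiments [3]. Its usual explanation is that the thermal boundary layers become convectively unstable, as in Howard's picture [10].

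The rigorous stability theory of rolls concerns small amplitudes, see for instance [12, 16]. Far from onset, there is a recent computer-assisted instability result for a scalar model equation [15]. For (1.1), we know of no result showing that rolls must become unstable as $\mathrm{Ra}\to\infty$. The basic obstacle is that large-amplitude rolls are not explicit, and their asymptotic description has never been justified.

A related question is how much heat rolls carry, as measured by the Nusselt number $\mathrm{Nu}$. The boundary layer theory of Roberts [18], refined in [11, 20], predicts $\mathrm{Nu}\sim\mathrm{Ra}^{1/5}$ at fixed wavelength. The exponent $3/10$ appears for the optimal wavelength in the single-mode theory of Chan [4]. The available rigorous upper bounds [5, 6, 17] hold for all solutions of (1.1) and have exponent $1/3$.

### 1.1. Main results

We first specify the solutions under consideration.

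**Definition 1.1.** A *symmetric steady state of period $\Gamma$* is a smooth solution of (1.1), independent of $t$ and $y$, with $u=(-\psi_z,0,\psi_x)$, where $T$ and $\psi$ are $\Gamma$-periodic in $x$, $T$ is even in $x$ and $\psi$ is odd in $x$. We write $w=\psi_x$ for the vertical velocity. The state is an *$n$-roll* if, for each $z$, the interval $(0,\Gamma/2)$ can be divided into at most $n$ subintervals on each of which $w(\cdot,z)$ does not change sign.

A pattern with one updraft and one downdraft per period is a $2$-roll. Larger values of $n$ allow for secondary eddies. Denoting the average in $x$ by $\langle\cdot\rangle$, we set $\mathrm{Nu}=\langle wT-T_z\rangle$, which does not depend on $z$.

A *cross-roll mode* is a nonzero solution of the linearization of (1.1) whose temperature has the form
$$
e^{\mu t}\theta(x,z)\cos\beta y,\qquad \beta>0,
$$
with $\theta$ periodic in $x$ of period an integer multiple of $\Gamma$. Its growth rate is $\operatorname{Re}\mu$. Our main result is the following.

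**Theorem 1.2.** *There are constants $c_0,C,\mathrm{Ra}_0>0$ with the following property. If $\mathrm{Ra}\ge\mathrm{Ra}_0$, $\Gamma\le\mathrm{Ra}^{1/2}$ and $n\le \mathrm{Ra}^{c_0}$, then every $n$-roll of period $\Gamma$ has a cross-roll mode with*
$$
\operatorname{Re}\mu\ \ge\ \frac{\mathrm{Ra}^{7/10}}{Cn^2\log^5\mathrm{Ra}}.
$$

**Remark 1.3** (On the range of periods). Conduction can be unstable at wavenumber $k=2\pi/\Gamma$ only if $\mathrm{Ra}\ge(k^2+\pi^2)^3/k^2$, which implies $\Gamma\le\mathrm{Ra}^{1/2}$. Theorem 1.2 therefore covers the whole unstable band, and shows that the Busse balloon of $n$-rolls is bounded for each $n$.

**Remark 1.4** (On the shape of the rolls). The only restriction on the shape of the state is the number of sign changes of $w$. Equivalently, a stable symmetric steady state in this range of parameters must have, at some height, at least of order $\mathrm{Ra}^{c_0}$ updrafts within its minimal period. We do not exclude such multiscale states, nor do we prove that $n$ stays bounded along any particular branch of solutions.

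### 1.2. Heat transport and instability

Theorem 1.2 follows from two estimates which are incompatible for a stable roll. The first is the law of Roberts, as an upper bound.

**Theorem 1.5.** *There are constants $C,\mathrm{Ra}_0>0$ such that, for $\mathrm{Ra}\ge\mathrm{Ra}_0$, every $n$-roll of period $\Gamma\le\mathrm{Ra}^{1/2}$ satisfies*
$$
\mathrm{Nu}\le Cn^2\log^2\mathrm{Ra}\ \min\big\{(\mathrm{Ra}/\Gamma^2)^{1/5},\ \mathrm{Ra}^{3/10}\big\}.
$$

In particular, rolls with bounded $n$ cannot attain the exponent $1/3$ at any of these wavelengths. This is in contrast with Prandtl number one, where the computations of Wen, Goluskin and Doering [21] indicate that optimal rolls do attain it.

The second estimate makes no assumption on $n$.

**Theorem 1.6.** *There are constants $c_1,C,\mathrm{Ra}_0>0$ such that, for $\mathrm{Ra}\ge\mathrm{Ra}_0$, every symmetric steady state of period $\Gamma$ with*
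$$
\mathrm{Nu}\le\mathrm{Ra}^{c_1}(\mathrm{Ra}/\Gamma^2)^{1/5}\tag{1.2}
$$
*has a cross-roll mode with $\operatorname{Re}\mu\ge \mathrm{Ra}/(C\,\mathrm{Nu}\log^3\mathrm{Ra})$.*

**Remark 1.7** (On lower bounds). Theorem 1.6 is also a lower bound on the Nusselt number of stable states. Some hypothesis is needed for such a bound, since conduction always has $\mathrm{Nu}=1$. Földes and Park [7] obtain a lower bound by adding random forcing. Here the equations are unforced.

### 1.3. Main difficulties and discussion

A boundary layer of thickness $1/\mathrm{Nu}$ has a buoyant growth rate of order $\mathrm{Ra}/\mathrm{Nu}$. There are two difficulties in turning this into an eigenvalue.

The first is that advection is not a small perturbation. In the scaling of Roberts, $|u|\sim\mathrm{Ra}^{3/5}$ and $\mathrm{Nu}\sim\mathrm{Ra}^{1/5}$. A disturbance of the size of the boundary layer is then swept at the rate $|u|\,\mathrm{Nu}\sim \mathrm{Ra}^{4/5}$, which equals the buoyant rate. We use the steady equation to replace $|u|$ by the product of $|u|$ and the local oscillation of $T$. This product is smaller by a power of $\mathrm{Ra}$, because $T$ is homogenized along and across fast streamlines. To quantify this, we combine a maximum principle for a conjugate function of $T$ with Widman's hole-filling argument [22].

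The second difficulty is that the linearized operator is not normal, so an approximate eigenfunction need not lie near any spectrum. We reduce the eigenvalue problem to a holomorphic family of nearly Hermitian matrices, of size polynomial in $\mathrm{Ra}$. We then apply the complex-analytic argument by which Tang and Zworski [19] pass from quasimodes to resonances.

### Plan of the paper

Section 2 collects estimates valid for all symmetric steady states. In Section 3 we prove Theorem 1.5 and, assuming Theorem 1.6, deduce Theorem 1.2. Section 4 contains the homogenization estimates, and Section 5 the proof of Theorem 1.6. Some remaining questions are discussed in Section 6.

## 2. Toolbox

### 2.1. Rescaled variables and basic identities

We measure lengths in units of $\mathrm{Ra}^{-1/3}$ and times in units of $\mathrm{Ra}^{-2/3}$. This sets the Rayleigh number in (1.1) equal to one. Define
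$$
H=\mathrm{Ra}^{1/3},\qquad L=\Gamma H,\qquad F=\frac{\mathrm{Nu}}H,\qquad \delta=\frac1F,\qquad \Phi=FL,\qquad \Lambda=\log H.
$$
Thus $\Phi$ is the heat flux through one period and $\delta$ is the conductive thickness. Throughout, $H$ is large, and the constants implicit in $\lesssim$ and $\approx$ are absolute.

From now on $\nabla=(\partial_x,\partial_z)$, $\nabla^\perp=(-\partial_z,\partial_x)$ and $u=\nabla^\perp\psi$. In $\Omega=(\mathbb R/L\mathbb Z)\times(0,H)$ we have
$$
\Delta^2\psi=-T_x,\qquad u\cdot\nabla T=\Delta T,\qquad \psi=\psi_z=0\ \text{ on }\{z=0,H\}.\tag{2.1}
$$
The functions $\psi,\psi_x,\psi_z$ have zero horizontal mean. The maximum principle gives $0\le T\le1$, so $-T_z\ge0$ on both plates. Testing the equations with $T$ and $\psi$, we find
$$
\langle wT\rangle-\langle T\rangle'=F,\qquad \int_\Omega|\nabla T|^2=\Phi,\qquad \int_\Omega|\nabla^2\psi|^2=L(FH-1).\tag{2.2}
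$$
In particular $\delta\le H$, and
$$
|\langle wT\rangle(z)|\le\langle w^2\rangle^{1/2}(z)\le(zFH)^{1/2}.\tag{2.3}
$$

**Lemma 2.1.** *One has $F\lesssim H^{1/2}$. Moreover, either $\mathrm{Nu}\le2$ or $L\ge H^{1/4}$.*

*Proof.* We may assume $\mathrm{Nu}>2$. Average the first identity in (2.2) over $(0,h)$ with $h=2/F\le H$. By (2.3), $F\le1/h+(hFH)^{1/2}$, which gives the first claim. Next, Poincaré's inequality in $x$ yields
$$
\|\nabla^2\psi\|_{L^2}^2=-\int_\Omega\psi T_x\le (L/2\pi)^2\|\psi_{xx}\|_{L^2}\,\Phi^{1/2}.
$$
Together with (2.2), this gives $H-\delta\le(L/2\pi)^4$. Since $\delta<H/2$, the second claim follows. $\square$

### 2.2. Estimates near the plates

The next lemma uses the weight $1/z$ introduced by Doering, Otto and Reznikoff [6]; see also [17].

**Lemma 2.2.** *For $H^{-4}\le h\le H$,*
$$
\int_0^h\langle|\nabla\psi|^2\rangle\,dz\lesssim\Lambda^2Fh^3 .
$$
*The same bound holds on $(H-h,H)$.*

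*Proof.* The functions $f=\psi/z^2$ and $g=w/z$ are smooth up to the boundary. For each $x$, integration by parts gives
$$
\int_0^H\psi_{zzzz}\frac\psi z=2f(x,0)^2+\int_0^H(z^2f)_{zz}(zf)_{zz}=f(x,0)^2+\int_0^Hz^3f_{zz}^2,
\qquad
-\int_0^Hw_{zz}\frac wz=\int_0^Hzg_z^2 .
$$
Also $\int zf_z^2=-\int z^2f_zf_{zz}$, so that $\int zf_z^2\le\int z^3f_{zz}^2$. Testing the first equation in (2.1) with $\psi/z$, we obtain
$$
\int_0^Hz\langle f_z^2+g_z^2\rangle\,dz\le\int_0^H\frac{\langle wT\rangle}z\,dz .\tag{2.4}
$$

Let $z_0=F/H$, so that $H^{-2}\le z_0\le H$. By (2.3), $|\langle wT\rangle|\le F(z/z_0)^{1/2}$. Hence $(0,z_0)$ contributes at most $2F$ to the right-hand side of (2.4), and $1-\langle T\rangle(z_0)\le2Fz_0$. On $(z_0,H)$ we write $\langle wT\rangle=F+(\langle T\rangle-1)'$ and integrate by parts, using $T\le1$:
$$
\int_{z_0}^H\frac{\langle wT\rangle}z\le F\log\frac H{z_0}+\frac{1-\langle T\rangle(z_0)}{z_0}\lesssim F\Lambda .
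$$
Both sides of (2.4) are therefore $O(F\Lambda)$. Since $f$ and $g$ vanish at $z=H$, it follows that $\langle f^2+g^2\rangle(z)\lesssim F\Lambda\log(H/z)$. We conclude by inserting these bounds in $\psi_z=2zf+z^2f_z$ and $\psi_x=zg$. The upper plate is treated by the reflection $(z,T,\psi)\mapsto(H-z,1-T,-\psi)$. $\square$

As a consequence, the mean temperature has a substantial drop at some scale not much smaller than $\delta$.

**Lemma 2.3.** *There are a length $\ell$ with $\delta/\Lambda^2\lesssim\ell\le H$ and a real function $b\in C_c^\infty(0,H)$, supported in an interval of length $\lesssim\ell$, such that*
$$
|b^{(k)}|\lesssim\ell^{-k}\quad(0\le k\le3),\qquad -\int_0^H\langle T\rangle'\,b^2\,dz\gtrsim\Lambda^{-1}.
$$

*Proof.* Take a Whitney partition $\sum_{j\in\mathbb Z}b_j^2=1$ of $(0,H)$, with $b_j$ adapted to the scale $2^{-|j|}H$ and with negative indices near $z=0$. The function $\vartheta=\sum_{j\le-J}b_j^2$ equals one near $0$ and is supported in $[0,h]$, where $h\approx2^{-J}H$. Moreover $|\vartheta^{(k)}|\lesssim h^{-k}$ for $k\le4$. Testing (2.1) with $\vartheta\psi$ and using Lemma 2.2, we get for $h\ge H^{-4}$
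$$
\int\vartheta\langle wT\rangle=\int\Big(\vartheta\langle|\nabla^2\psi|^2\rangle-\vartheta''\langle|\nabla\psi|^2+\psi_z^2\rangle+\tfrac12\vartheta''''\langle\psi^2\rangle\Big)\ge-C\Lambda^2Fh .
$$
By (2.2), $-\int\vartheta\langle T\rangle'\le C\Lambda^2Fh$. We choose $h\approx\delta/\Lambda^2$ so that this is at most $1/4$, which is admissible by Lemma 2.1. The same holds at the upper plate. Since $-\int_0^H\langle T\rangle'=1$, the remaining $2J-1\lesssim\Lambda$ indices account for a drop of at least $1/2$. One of them gives the required $b$. $\square$

### 2.3. A conjugate function for the temperature

The following function is the heat function of Kimura and Bejan [14] minus $\psi T$. Amick [1] uses its analogue for the vorticity of steady Navier–Stokes flows.

**Lemma 2.4.** *There is a function $\chi$ on $\mathbb R\times[0,H]$ such that*
$$
\nabla\chi=\nabla^\perp T-\psi\nabla T,\qquad |\chi-Fx|\le\Phi/2.\tag{2.5}
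$$

*Proof.* The field $\nabla^\perp T-\psi\nabla T$ has curl $\Delta T-u\cdot\nabla T=0$, so it has a potential $\chi$ with $\chi(0,0)=0$. Solving for $\nabla T$ gives
$$
\nabla T=-\alpha(\psi\nabla\chi+\nabla^\perp\chi),\qquad \alpha=(1+\psi^2)^{-1}.
$$
Taking the curl, we obtain $\nabla\cdot(\alpha\nabla\chi)+\nabla^\perp(\alpha\psi)\cdot\nabla\chi=0$. Thus $\chi$ obeys the maximum principle.

On $x=0$ and $x=L/2$ we have $\psi=T_x=0$, so $\chi$ equals $0$ and $\Phi/2$ there, respectively. On the plates, $\chi_x=-T_z\ge0$. Hence $0\le\chi\le\Phi/2$ for $0\le x\le L/2$. Since $\chi-Fx$ is odd and $L$-periodic, the bound follows. $\square$

## 3. The heat transport of rolls

We first explain how the main result follows from the other two.

*Proof of Theorem 1.2.* Take $c_0=c_1/3$. For large $\mathrm{Ra}$, Theorem 1.5 gives both (1.2) and $\mathrm{Nu}\lesssim n^2\mathrm{Ra}^{3/10}\log^2\mathrm{Ra}$. Theorem 1.6 then provides the mode and its growth rate. $\square$

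### 3.1. Proof of Theorem 1.5

By Lemma 2.1, we may assume $H^{1/4}\le L\le H^{5/2}$. In this range $HL^{-2/5}=(\mathrm{Ra}/\Gamma^2)^{1/5}\le\mathrm{Ra}^{3/10}$. Since $\mathrm{Nu}=H\Phi/L$, it suffices to prove $\Phi\lesssim n^2\Lambda^2L^{3/5}$. This is the case $I=[0,L/2]$ of the next proposition, where $q=-T_z(\cdot,0)\ge0$ denotes the flux through the lower plate.

**Proposition 3.1.** *For an $n$-roll with $1\le L\le H^{5/2}$ and every interval $I\subset[0,L/2]$,*
$$
\int_Iq\,dx\lesssim n\Lambda\,\Phi^{1/2}(1+|I|)^{3/10}.\tag{3.1}
$$

*Proof.* It is enough to consider an interval $I$ maximizing $(1+|I|)^{-3/10}\int_Iq$. Write $X=|I|$ and $m=\int_Iq$, and define $\xi$ by
$$
1+\xi=(8n)^{-10/3}(1+X).
$$

**Case 1: $\xi\le1$.** Let $\Theta\ge0$ be a $1$-Lipschitz function equal to one on $I\times\{0\}$ and supported within distance one of this segment. Testing $\nabla\cdot(uT-\nabla T)=0$ with $\Theta$ and using Lemma 2.2 with $h=1$, we get
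$$
m\le\int(|u|+|\nabla T|)|\nabla\Theta|\lesssim(1+X)^{1/2}\Lambda\Phi^{1/2}.
$$
Since $1+X\lesssim n^{10/3}$, this implies (3.1).

**Case 2: $\xi>1$.** Now $\xi\gtrsim n^{-10/3}X$. By maximality, each subinterval of $I$ of length at most $\xi$ carries a flux of at most $m/(8n)$. Set
$$
h=16X\Phi/m^2 .
$$
If $h>H$, then $m^2\le16X\Phi/H\le16X^{3/5}\Phi$, and (3.1) holds. Suppose therefore that $h\le H$. Note that $h\ge1/\Phi\ge H^{-4}$ by Lemma 2.1.

By (2.2), there is a height $z_*\in(0,h)$ such that
$$
\int_I|T_z(x,z_*)|\,dx\le(X\Phi/h)^{1/2}=m/4.\tag{3.2}
$$
Let $g(x)=\int_0^h(|\psi_z|+|T_x|)\,dz$. Then $|\psi(x,z_*)|\le g(x)$, and Lemma 2.2 gives
$$
\|g\|_{L^2(0,L)}\lesssim\Phi^{1/2}(\Lambda h^2+h^{1/2}).
$$

Divide $I$ into at most $n$ intervals on which $w(\cdot,z_*)$ has one sign, and discard those shorter than $2\xi$. In each remaining interval, choose points $x_j^-\le x_j^+$ within distance $\xi$ of its left and right endpoints, such that
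$$
g(x_j^\pm)\le\xi^{-1/2}\|g\|_{L^2(0,L)}.
$$
The part of $I$ outside the intervals $[x_j^-,x_j^+]$ carries a flux of at most $m/4$. Since $w(\cdot,z_*)$ has one sign on $[x_j^-,x_j^+]$,
$$
\Big|\int_{x_j^-}^{x_j^+}wT(x,z_*)\,dx\Big|\le|\psi(x_j^+,z_*)-\psi(x_j^-,z_*)|\le g(x_j^-)+g(x_j^+).
$$
The flux of $uT-\nabla T$ through the vertical sides of $[x_j^-,x_j^+]\times[0,z_*]$ obeys the same bound. We apply the divergence theorem in these rectangles, sum over $j$ and use (3.2), obtaining
$$
\frac m2\le4n\,\xi^{-1/2}\|g\|_{L^2(0,L)}\lesssim n^{8/3}X^{-1/2}\Phi^{1/2}(\Lambda h^2+h^{1/2}).
$$
Substituting the value of $h$, we see that
$$
m^5\lesssim n^{8/3}\Lambda X^{3/2}\Phi^{5/2}\qquad\text{or}\qquad m^2\lesssim n^{8/3}\Phi .
$$
The first alternative implies (3.1) directly. So does the second, because $(1+X)^{3/10}\ge8n$. $\square$

## 4. Homogenization on fast streamlines

In this section and the next we work under the hypothesis of Theorem 1.6. An absolute constant $\sigma\in(0,1/64]$ is fixed in Step 2 below, and we take $c_1=\sigma/100$. The constants appearing before that choice do not depend on $\sigma$.

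Condition (1.2) reads $\delta\ge H^{-3c_1}L^{2/5}$. By Lemma 2.1, this gives $\delta\ge H^{1/11}$, and then $L\le\delta^{5/2+\sigma}$. Replacing the period by an integer multiple preserves the symmetry and the value of $\delta$. We may therefore assume
$$
\delta\le H\le\delta^{11},\qquad L\approx\delta^{5/2+\sigma},\qquad \Phi\approx\delta^{3/2+\sigma}.\tag{4.1}
$$
In particular, $\delta$ is large and $\Lambda\approx\log\delta$.

We regard the solution as defined in the layer $D=\mathbb R\times(0,H)$, and extend $\psi$ by zero to a $C^{1,1}$ function on $\mathbb R^2$. Oscillations and integrals involving $T$ or $\chi$ are taken within $D$.

**Proposition 4.1.** *For every disc $B$ of radius $\delta^{3/2}$ centered in $D$,*
$$
\|\nabla u\|_{L^\infty}\lesssim\delta^{1-\sigma},\qquad \sup_B|u|\ \operatorname*{osc}_BT\lesssim\delta^{2-\sigma}.\tag{4.2}
$$

### 4.1. An oscillation estimate

Fix $\mathbf x_0\in D$ and let $B_r$ be the disc of radius $r$ centered there. For $1\le r\le L/4$, set
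$$
A_r=B_{4r}\setminus B_r,\qquad \mathcal E(r)=\int_{B_r}|\nabla^2\psi|^2,\qquad e(r)=\mathcal E(4r)-\mathcal E(r).
$$
By Poincaré's inequality, there is an affine function $a$ such that
$$
\int_{A_r}r^{-4}|\psi-a|^2+r^{-2}|\nabla(\psi-a)|^2\lesssim e(r).\tag{4.3}
$$
We measure its size by $V(r)=|\nabla a|+|a(\mathbf x_0)|/r$.

**Lemma 4.2.** *There is an absolute constant $K_0$ such that, if $V(r)^2>K_0\,e(r)$, then $B_r\subset D$ and*
$$
\operatorname*{osc}_{B_r}T\lesssim\Big(\frac{\Phi^2}{rV(r)}\Big)^{1/3}.
$$

*Proof.* Write $V=V(r)$. Consider the squares centered at $\mathbf x_0$, with inradius in $(r,2r)$ and with a diagonal parallel to $\nabla a$. Their boundaries lie in $A_r$. By (2.2), (4.3), Fubini's theorem and the one-dimensional Sobolev inequality, one such square $\Sigma$ satisfies
$$
\sup_{\partial\Sigma}\big(r^{-1}|\psi-a|+|\nabla(\psi-a)|\big)\lesssim K_0^{-1/2}V,\qquad \int_{\partial\Sigma}|\nabla T|^2\lesssim\frac\Phi r .\tag{4.4}
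$$

Let $\partial_s$ be the derivative along $\partial\Sigma$. For large $K_0$ we have $|\partial_s\psi|\lesssim V$, and one of the following holds.

1. If $|a(\mathbf x_0)|\ge6r|\nabla a|$, then $|\psi|\approx rV$ on $\partial\Sigma$.
2. If $|a(\mathbf x_0)|<6r|\nabla a|$, then $|\partial_s\psi|\approx V$, so $\psi$ is monotone on each side.

In both cases $(\psi,\nabla\psi)$ does not vanish on $\partial\Sigma$. Hence $\partial\Sigma\subset D$, and so $B_r\subset\Sigma\subset D$.

Since $\operatorname{osc}T\le1$, we may assume that $rV/\Phi^2$ is large. Then $Q=(\Phi rV)^{1/3}$ is at least one and is a small fraction of $rV$. On each side of $\Sigma$, the set $\{|\psi|\le Q\}$ is either empty or an interval of length $\lesssim Q/V$. By (4.4), the oscillation of $T$ on it is $\lesssim(\Phi Q/(rV))^{1/2}$.

The rest of the side consists of at most two intervals. On each of them, the supremum and the total variation of $1/|\psi|$ are $\lesssim1/Q$, and $\int\psi^{-2}\,ds\lesssim1/(VQ)$. With $\tau$ the unit tangent, (2.5) gives
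$$
\partial_sT=\frac{\tau\cdot\nabla^\perp T}\psi-\frac{\partial_s\chi}\psi,\qquad \operatorname*{osc}_{\partial\Sigma}\chi\lesssim\Phi .
$$
We estimate the integral of the first term by the Cauchy–Schwarz inequality and integrate the second by parts. Altogether,
$$
\operatorname*{osc}_{\partial\Sigma}T\lesssim\Big(\frac{\Phi Q}{rV}\Big)^{1/2}+\Big(\frac\Phi{rVQ}\Big)^{1/2}+\frac\Phi Q\lesssim\Big(\frac{\Phi^2}{rV}\Big)^{1/3}.
$$
The maximum principle for $T$ completes the proof. $\square$

### 4.2. Proof of Proposition 4.1

**Step 1: The energy at the scale of the period.** Given $z_0$, test (2.1) with $\varrho\psi$, where $\varrho(z)=1/\cosh((z-z_0)/(K_1L))$. We have $|\varrho'|\le\varrho/(K_1L)$ and $|\varrho''|\le\varrho/(K_1L)^2$. If $K_1$ is a large absolute constant, Poincaré's inequality in $x$ absorbs the terms containing these derivatives. Hence
$$
\int_\Omega\varrho|\nabla^2\psi|^2\lesssim L\int_0^H\varrho\,(F+\langle T\rangle')\,dz\lesssim L(\Phi+1).
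$$
Using Poincaré's inequality in $x$ once more, we obtain on any disc of radius $L$
$$
\|\nabla u\|_{L^2(B_L)}+L^{-1}\|u\|_{L^2(B_L)}\lesssim(\Phi L)^{1/2}\approx\delta^{2+\sigma}.\tag{4.5}
$$

**Step 2: A dichotomy.** We claim that each $\mathbf x_0\in D$ satisfies at least one of
$$
B_{\delta^2}\subset D\quad\text{and}\quad\operatorname*{osc}_{B_{\delta^2}}T\lesssim\delta^{-1/4},\tag{4.6}
$$
$$
\|\nabla u\|_{L^2(B_{\delta^2})}+\delta^{-2}\|u\|_{L^2(B_{\delta^2})}\lesssim\delta^{2-2\sigma}.\tag{4.7}
$$

Let $\eta$ be a standard cutoff equal to one on $B_r$ and supported in $B_{2r}$. Since $-\psi T_x=\chi_x+T_z$, testing (2.1) with $\eta\psi$ gives
$$
\Big|\int\nabla^2\psi:\nabla^2(\eta\psi)\Big|=\Big|\int_D\eta\,(\chi_x+T_z)\Big|\lesssim\Phi r .
$$
In the last step we integrated by parts and used (2.5) and $0\le T\le1$. Together with (4.3), this yields
$$
\mathcal E(r)\lesssim e(r)+V(r)^2+\Phi r.\tag{4.8}
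$$

Set $r_j=4^{-j}\delta^{9/4}$ for $0\le j\le J$, where $r_J\in[\delta^2,4\delta^2)$. Suppose first that
$$
V(r_j)^2>K_0\,e(r_j)+\delta^{15/4}
$$
for some $j$. Then $\Phi^2/(r_jV(r_j))\lesssim\delta^{2\sigma-7/8}\le\delta^{-3/4}$, and Lemma 4.2 gives (4.6).

Otherwise, (4.8) gives $\mathcal E(r_j)\lesssim e(r_j)+\delta^{15/4+\sigma}$ for every $j$. Filling the hole, we find an absolute constant $\gamma\in(0,1)$ such that
$$
\mathcal E(r_j)\le\gamma\,\mathcal E(4r_j)+\delta^{15/4+\sigma}.
$$
Since $4^J\approx\delta^{1/4}$, we can now fix $\sigma\le1/64$, depending only on $\gamma$, so that $\gamma^J\lesssim\delta^{-6\sigma}$. Iterating and using (4.5), we get
$$
\mathcal E(4r_J)+V(r_J)^2\lesssim\delta^{4-4\sigma}.
$$
Poincaré's inequality on $B_{4r_J}$ and (4.3) now give (4.7).

**Step 3: The gradient.** Recall that $-\Delta u+\nabla p=Te_z$, and that a constant can be subtracted from $T$ by changing the pressure. The local $W^{2,p}$ estimates for the Stokes system, in the interior and at a flat no-slip boundary [8, Chapter IV], give after scaling
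$$
|\nabla u(\mathbf x_0)|\lesssim\rho^{-1}\|\nabla u\|_{L^2(B_\rho)}+\rho\operatorname*{osc}_{B_\rho}T,
$$
provided that $B_\rho\subset D$ or $\rho\le H/4$. If (4.6) holds, we take $\rho=\delta^{9/8}$ and use (4.5), obtaining the bound $\delta^{7/8+\sigma}$. If (4.7) holds, we take $\rho=\delta^{1-\sigma}$ and obtain the bound $\delta^{1-\sigma}$. This proves the first inequality in (4.2).

**Step 4: The velocity.** In two dimensions, the means of $u$ over concentric discs of radii $\rho$ and $2\rho$ differ by at most $C\|\nabla u\|_{L^2}$, with the norm taken on the larger disc. We sum over $O(\Lambda)$ dyadic radii and use Step 3 below radius one. Starting from (4.5), this gives $\|u\|_{L^\infty}\lesssim\Lambda\delta^{2+\sigma}$. Starting from (4.7), it gives $|u|\lesssim\Lambda\delta^{2-2\sigma}$ on $B=B_{\delta^{3/2}}$. In either case of the dichotomy,
$$
\sup_B|u|\ \operatorname*{osc}_BT\lesssim\Lambda\delta^{7/4+\sigma}+\Lambda\delta^{2-2\sigma}\lesssim\delta^{2-\sigma}.\qquad\square
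$$

## 5. Spectral bounds for the linearized problem

In this section we prove Theorem 1.6. We start with the finite-dimensional statement to which the problem will be reduced. For constant $E$ it is a form of Kahan's theorem on nearly Hermitian matrices [13]. The proof follows the method of [19].

**Lemma 5.1.** *There is an absolute constant $c>0$ with the following property. Let $S$ be a Hermitian $N\times N$ matrix with eigenvalue $1$, and let $M\ge\|S\|$. Let $E(\mu)$ be holomorphic in the disc $|\mu-1|<1/2$, with*
$$
\|E(\mu)\|\le\varepsilon,\qquad 0<\varepsilon\le c/\log(2NM).
$$
*Then $\mu-S-E(\mu)$ is singular at some point of the disc.*

*Proof.* Suppose not, and let $R(\mu)$ be the inverse. Since $S$ is Hermitian,
$$
\|R(\mu)\|\le2/|\operatorname{Im}\mu|\qquad\text{if }|\operatorname{Im}\mu|\ge2\varepsilon.\tag{5.1}
$$
The function $N\log(3M)-\log|\det(\mu-S-E(\mu))|$ is harmonic and nonnegative. By (5.1), it is at most $N\log(24M)$ at $\mu=1+i/4$. Harnack's inequality, together with the bound $\|W^{-1}\|\le\|W\|^{N-1}/|\det W|$ for an invertible matrix $W$, then gives
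$$
\|R(\mu)\|\le\exp(CN\log(2M))\qquad\text{for }|\mu-1|\le3/8 .
$$

For real $\mu_0$ with $|\mu_0-1|\le1/8$, consider
$$
R(\mu)\exp\Big(-\cosh\frac{\mu-\mu_0}{2\varepsilon}\Big)
$$
in the rectangle $|\operatorname{Re}\mu-\mu_0|\le1/8$, $|\operatorname{Im}\mu|\le2\varepsilon$. On the horizontal sides its norm is at most $1/\varepsilon$. On the vertical sides it is at most
$$
\exp\big(CN\log(2M)-\tfrac14e^{1/(16\varepsilon)}\big)\le1,
$$
if $c$ is small. By the maximum principle, $\|R(\mu)\|\le e/\varepsilon$ on the segment $\operatorname{Re}\mu=\mu_0$ of the rectangle.

Combining this with (5.1), we have $\|R(\mu)\|\le6/|\operatorname{Im}\mu|$ on the circle $|\mu-1|=1/8$. Since $\log\|R\|$ is subharmonic,
$$
\log\|R(1)\|\le\frac1{2\pi}\int_0^{2\pi}\log\frac{48}{|\sin t|}\,dt=\log96 .
$$
On the other hand, applying $1-S-E(1)$ to an eigenvector of $S$ with eigenvalue $1$ shows that $\|R(1)\|\ge1/\varepsilon$. This is a contradiction for small $c$. $\square$

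### 5.1. Formulation of the eigenvalue problem

Let $\ell$ and $b$ be given by Lemma 2.3, and choose $\beta=1/\ell$. We write $\|\cdot\|$ for the norm of $L^2(\Omega)$ and set
$$
\|f\|_1^2=\|\nabla f\|^2+\beta^2\|f\|^2,
$$
with associated inner product $(\cdot,\cdot)_1$. Thus $\|f\|\le\ell\|f\|_1$.

The velocity of a cross-roll mode is $e^{\mu t}(v_1\cos\beta y,\ v_2\sin\beta y,\ v_3\cos\beta y)$. Writing $v'=(v_1,v_3)$, its amplitude belongs to the Hilbert space
$$
Y=\{v\in H^1_0(\Omega;\mathbb C^3):\ \nabla\cdot v'+\beta v_2=0\},
$$
equipped with $\|\cdot\|_1$. The linearized equations are
$$
(\mu+u\cdot\nabla-\Delta+\beta^2)\theta=-v'\cdot\nabla T,\qquad\theta\in H^1_0(\Omega),\tag{5.2}
$$
$$
(v,\varphi)_1=\int_\Omega\theta\bar\varphi_3\qquad\text{for all }\varphi\in Y.\tag{5.3}
$$
For $\operatorname{Re}\mu>0$ and $v\in Y$, let $\theta$ be the unique solution of (5.2), and define $K(\mu)v\in Y$ by $(K(\mu)v,\varphi)_1=\int\theta\bar\varphi_3$. The operator $K(\mu)$ is holomorphic in $\mu$, and any nonzero solution of $v=K(\mu)v$ gives a cross-roll mode.

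We will compare $\mu K(\mu)$ with the operator $G$ obtained by omitting advection and diffusion. For $\zeta\in H^1_0(\Omega)$, set
$$
\mathfrak a(v,\zeta)=-\int_\Omega\zeta\,v'\cdot\nabla T=\int_\Omega T\,(v'\cdot\nabla\zeta-\beta v_2\zeta),
$$
and define $(Gv,\varphi)_1=\mathfrak a(v,\bar\varphi_3)$. Since $0\le T\le1$,
$$
|\mathfrak a(v,\zeta)|\le\|v\|\,\|\zeta\|_1,\qquad\|G\|_{Y\to Y}\le\ell.\tag{5.4}
$$

Let $A$ be the Stokes operator, that is, the self-adjoint operator associated with $(\cdot,\cdot)_1$ on the closure of $Y$ in $L^2$. We use the estimate $\|\nabla^2v\|\lesssim\|Av\|$, whose constant is independent of $L$, $H$ and $\beta$. Indeed, the estimate is invariant under scaling. In the infinite layer of height one it is the usual $H^2$ estimate for the Stokes operator (combine [9, Lemma 1] with Poincaré's inequality). By Plancherel's theorem, it then holds uniformly at each nonzero horizontal frequency.

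Set $\kappa=\delta^{\sigma/2}$. Let $P$ be the spectral projection of $A$ onto eigenvalues at most $\kappa^2/\ell^2$, and let $P^\perp=1-P$. These projections are orthogonal in $Y$, and
$$
\|\nabla^2Pv\|\lesssim\frac\kappa\ell\|v\|_1,\qquad\|P^\perp v\|\le\frac\ell\kappa\|v\|_1 .\tag{5.5}
$$
By min–max comparison with the Dirichlet Laplacian and by (4.1),
$$
N:=\dim PY\lesssim(1+\kappa L/\ell)\,\kappa H/\ell\le\delta^{20}.
$$
Finally, let $S$ be the Hermitian part of $PGP$ on $PY$, and let $\lambda$ be its largest eigenvalue.

### 5.2. Proof of Theorem 1.6

We repeatedly use the inequality $\delta\lesssim\Lambda^2\ell$.

**Step 1: The buoyant growth rate.** The field $v^0=(0,-\ell b',b)$ belongs to $Y$ and satisfies
$$
\|v^0\|_1^2\lesssim L/\ell,\qquad \|Av^0\|^2\le\|(\beta^2-\Delta)v^0\|^2\lesssim L/\ell^3 .
$$
Therefore $\|P^\perp v^0\|_1\le(\ell/\kappa)\|Av^0\|\lesssim\kappa^{-1}(L/\ell)^{1/2}$. By (5.4) and Lemma 2.3,
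$$
\operatorname{Re}(GPv^0,Pv^0)_1\ge-L\int_0^H\langle T\rangle'b^2-\frac{CL}\kappa\gtrsim\frac L\Lambda .
$$
Consequently,
$$
\delta/\Lambda^3\lesssim\ell/\Lambda\lesssim\lambda\le\|S\|\le\ell.\tag{5.6}
$$
From now on we assume $|\mu-\lambda|<\lambda/2$.

**Step 2: The transposed equation.** Given $\varphi\in Y$ with $\|\varphi\|_1=1$, let $\zeta\in H^2\cap H_0^1$ solve
$$
(\mu-u\cdot\nabla-\Delta+\beta^2)\zeta=\bar\varphi_3.\tag{5.7}
$$
Then $(K(\mu)v,\varphi)_1=\mathfrak a(v,\zeta)$. Multiply (5.7) by $(\beta^2-\Delta)\bar\zeta$ and take real parts. Since $u$ is divergence-free and $u,\varphi$ vanish on the plates,
$$
\operatorname{Re}\mu\,\|\zeta\|_1^2+\|(\beta^2-\Delta)\zeta\|^2\le\|\nabla u\|_{L^\infty}\|\zeta\|_1^2+\|\zeta\|_1 .
$$
By (4.2) and (5.6), $\|\nabla u\|_{L^\infty}\le\lambda/4$. Hence
$$
\|\zeta\|_1\lesssim\lambda^{-1},\qquad\|\zeta\|\lesssim\Lambda,\qquad\|\nabla^2\zeta\|\le\|(\beta^2-\Delta)\zeta\|\lesssim\lambda^{-1/2}.\tag{5.8}
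$$
In particular, (5.4) gives $\|K(\mu)v\|_1\lesssim\|v\|/\lambda$. By (5.5),
$$
\|K(\mu)\|_{Y\to Y}\lesssim\Lambda,\qquad\|K(\mu)P^\perp\|_{Y\to Y}\lesssim\Lambda/\kappa.\tag{5.9}
$$

**Step 3: Removing advection and diffusion.** We claim that
$$
\|P(\mu K(\mu)-G)P\|_{Y\to Y}\lesssim\Lambda^5\delta^{-\sigma}\ell.\tag{5.10}
$$
Let $v,\varphi\in PY$ be unit vectors, and set $Z=u\cdot\nabla v'-v'\cdot\nabla u$. The steady equation for $T$ gives
$$
u\cdot\nabla(v'\cdot\nabla T)=Z\cdot\nabla T+v'\cdot\nabla\Delta T .
$$
Using (5.7) and integrating by parts, we obtain
$$
((\mu K-G)v,\varphi)_1=\int\zeta\,Z\cdot\nabla T+\int\zeta\,v'\cdot\nabla\Delta T+\int(v'\cdot\nabla T)(\beta^2-\Delta)\zeta=:\mathcal I_1+\mathcal I_2+\mathcal I_3 .
$$

To estimate $\mathcal I_1$, take a partition of unity $\{\eta_i\}$ on $\Omega$ with bounded overlap, subordinate to discs of radius $\delta^{3/2}$ centered in $\Omega$, with $|\nabla\eta_i|\lesssim\delta^{-3/2}$. Let $T_i$ be the value of $T$ at the center of the $i$-th disc. Then
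$$
\mathcal I_1=-\sum_i\int(T-T_i)\,\nabla\cdot(\eta_i\zeta Z),\qquad\nabla\cdot Z=-\beta\,u\cdot\nabla v_2 .
$$
On the support of $\eta_i$, Proposition 4.1 gives
$$
|T-T_i||Z|\lesssim\delta^{2-\sigma}|\nabla v|+\delta^{1-\sigma}|v|,\qquad|T-T_i||\nabla\cdot Z|\lesssim\beta\delta^{2-\sigma}|\nabla v| .
$$
By (5.6) and (5.8), it follows that
$$
|\mathcal I_1|\lesssim(\delta^{2-\sigma}+\delta^{1-\sigma}\ell)\big(\|\zeta\|_1+\delta^{-3/2}\|\zeta\|\big)\lesssim\Lambda^2\delta^{1-\sigma}\ell\cdot\frac{\Lambda^3}\delta=\Lambda^5\delta^{-\sigma}\ell .
$$

For the other two terms, we use the Sobolev inequality
$$
\|f\|_{L^\infty}\lesssim\rho^{-1}\|f\|+\rho\|\nabla^2f\|,\qquad\rho\le\min\{L,H\}.
$$
Taking $\rho=\delta$ for $v$ and $\rho=\delta^{1/4}$ for $\zeta$, we get from (5.5) and (5.8)
$$
\|v\|_{L^\infty}\lesssim\kappa\Lambda^4\ell/\delta,\qquad\|\zeta\|_{L^\infty}\lesssim\Lambda^2\delta^{-1/4}.
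$$
The product $\zeta v'$ vanishes to second order on the plates, so $\mathcal I_2=\int\nabla T\cdot\nabla(\nabla\cdot(\zeta v'))$. We now use (2.2) and the inequality $\|\nabla f\|_{L^4}^2\lesssim\|f\|_{L^\infty}\|\nabla^2f\|$, valid for $f$ vanishing on the plates. This gives
$$
\begin{aligned}
|\mathcal I_2|+|\mathcal I_3|&\lesssim\Phi^{1/2}\Big(\|v\|_{L^\infty}\|(\beta^2-\Delta)\zeta\|+\|\zeta\|_{L^\infty}\|\nabla^2v\|\Big)\\
&\lesssim\delta^{3/4+\sigma/2}\cdot\kappa\Lambda^6\ell\,\delta^{-3/2}\lesssim\delta^{-1/2}\ell .
\end{aligned}
$$
The claim (5.10) follows.

**Step 4: $PGP$ is nearly Hermitian.** For unit vectors $v,\varphi\in PY$, let $W=v_1\bar\varphi_3-v_3\bar\varphi_1$. This function vanishes to second order on the plates, and (5.5) gives $\|\Delta W\|_{L^1}\lesssim\kappa$. By the first equation in (2.1),
$$
(Gv,\varphi)_1-\overline{(G\varphi,v)_1}=-\int T_xW=\int\Delta\psi\,\Delta W .
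$$
Hence, by (4.2),
$$
\|PGP-S\|\lesssim\kappa\delta^{1-\sigma}\lesssim\Lambda^2\delta^{-\sigma/2}\ell.\tag{5.11}
$$

**Step 5: Conclusion.** By (5.9), the operator $1-P^\perp KP^\perp$ is invertible, with inverse of norm at most $2$. Eliminating $P^\perp v$, we see that $v=K(\mu)v$ has a nonzero solution if and only if $1$ is an eigenvalue of
$$
K_P(\mu)=PKP+PKP^\perp(1-P^\perp KP^\perp)^{-1}P^\perp KP
$$
on $PY$. Write $\mu K_P(\mu)=S+E(\mu)$. Then $E$ is holomorphic for $|\mu-\lambda|<\lambda/2$. By (5.6) and (5.9)–(5.11),
$$
\|E(\mu)\|\lesssim\Lambda^5\delta^{-\sigma/2}\ell+\lambda\Lambda^2/\kappa\lesssim\Lambda^6\delta^{-\sigma/2}\lambda .
$$

After dividing $\mu$, $S$ and $E$ by $\lambda$, we can apply Lemma 5.1 with $\varepsilon=\delta^{-\sigma/3}$, $M\approx\Lambda$ and $N\lesssim\delta^{20}$, provided that $\delta$ is large. We obtain a cross-roll mode with
$$
\operatorname{Re}\mu>\lambda/2\gtrsim\delta/\Lambda^3 .
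$$
In the original variables, growth rates are multiplied by $H^2$. Since $H^2\delta=\mathrm{Ra}/\mathrm{Nu}$, the theorem is proved. $\square$

## 6. Concluding remarks

We close with some questions that the argument leaves open.

### On multiscale steady states

Theorem 1.5 uses the bound on the number of updrafts in an essential way. A steady state with many small plumes near the plates might transport enough heat to violate (1.2). We do not know whether every two-dimensional steady state is unstable at large Rayleigh number.

### On two-dimensional perturbations

The spanwise wavenumber $\beta=1/\ell$ provides the inequality $\|v\|\le\ell\|v\|_1$, which removes the interaction with the largest scales. Proving that rolls are unstable to perturbations independent of $y$ would require control of that interaction.

### On the sharpness of the heat transport bound

The exponents in Theorem 1.5 agree with the formal theories [4, 18]. We have not proved that rolls attaining them exist.

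### On finite Prandtl number

We used the Stokes equation in Lemma 2.2, in Proposition 4.1 and in the reduction of Section 5. At a fixed finite Prandtl number, inertia affects all three, and the boundedness of the Busse balloon does not follow from our results.
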